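\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ht}{H^0_{(2)}}
\newcommand{\lm}{\lambda_{\min}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Orthogonal bisectional curvature and uniformisation]{Orthogonal bisectional curvature, Monge-Amp\`ere mass, and uniformisation of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete noncompact K\"ahler surface with positive Ricci curvature and positive orthogonal bisectional curvature is biholomorphic to $\C^2$. This settles the two-dimensional case of the uniformisation problem for orthogonal bisectional curvature, with no assumption on volume growth, curvature bounds or topology. Such a surface may carry no nonconstant Lipschitz plurisubharmonic function. We use truncated Bellman operators to construct a substitute, a bounded semipositive form of finite Monge-Amp\`ere mass.
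\end{abstract}
\maketitle

\section{Introduction}
The orthogonal bisectional curvature $B^\perp$ of a K\"ahler manifold is the restriction of $R(v,\bar v,w,\bar w)$ to orthogonal pairs of unit $(1,0)$-vectors. By Chen \cite{Ch}, Gu and Zhang \cite{GZ} and Wilking \cite{Wi}, the Frankel conjecture remains true if positive bisectional curvature ($BK>0$) is weakened to $B^\perp>0$. Its noncompact counterpart is Yau's conjecture \cite{Y} that a complete noncompact K\"ahler manifold with $BK>0$ is biholomorphic to $\C^n$. One can ask whether this too holds with $B^\perp>0$ and $\Ric>0$ in place of $BK>0$.

For $BK>0$, Datar, Pingali and Seshadri treated surfaces of positive sectional curvature \cite{DPS1} and announced the general case of surfaces \cite{DPS3}, and OpenAI \cite{OAI} has announced a proof in all dimensions. Ni and Niu \cite{NN} proved gap and Liouville theorems under $B^\perp\ge0$ and $\Ric\ge0$. Conditional uniformisation results for surfaces are due to Wu \cite{Wu}. We answer the question in dimension two.

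\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a connected, complete, noncompact K\"ahler surface with $\Ric\ge0$ and $B^\perp\ge0$. If each of these curvatures is positive at some point, then $X$ is biholomorphic to $\C^2$.
\end{theorem}

This contains Yau's conjecture for surfaces, and the proof does not use the announced results. The hypothesis is strictly weaker than $BK>0$. Indeed, on $\C^2$ put $s=\log|z|^2$ and $\omega=\sqrt{-1}\partial\bar\partial\Phi(s)$, where $x=\Phi'(s)$ solves $s=\log x+2x+x^2/2$. If $e_1$ is radial and $e_2$ is tangential, the curvature is determined by
$$R_{1\bar11\bar1}=\frac{4-2x}{(1+x)^4},\qquad R_{1\bar12\bar2}=\frac{2}{(1+x)^3},\qquad R_{2\bar22\bar2}=\frac{4+2x}{(1+x)^2}.$$
The conditions $\Ric>0$ and $B^\perp>0$ amount to the positivity of $R_{1\bar12\bar2}$ and of the three pairwise sums. They hold, although $R_{1\bar11\bar1}<0$ for $x>2$. The metric is complete, and the distance $r$ from the origin is comparable to $x^{3/2}$. So volumes of balls and $\log|z|$ both grow like $r^{4/3}$. This is below the quadratic volume growth that $BK>0$ forces \cite{CZ1}, and every Lipschitz plurisubharmonic (psh) function is constant.

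We now describe the proof. The work \cite{DPS1,DPS2,DPS3} rests on Lipschitz psh functions of finite Monge-Amp\`ere mass. By the example these need not exist here, so we use the following notion. A \emph{finite mass weight} is a pair $(\Theta,\phi)$ such that
\begin{enumerate}
\item $\Theta$ is a smooth, bounded, exact, positive $(1,1)$-form with Lipschitz trace, and $\phi$ is a bounded Lipschitz function;
\item $\Theta+\sqrt{-1}\partial\bar\partial\phi$ is a bounded semipositive form whose Bedford-Taylor square \cite{BT} vanishes outside a compact set.
\end{enumerate}

\begin{prop}\label{prop:unif}
Let $X$ be a simply connected, complete, noncompact K\"ahler surface with $B^\perp\ge0$, $\Ric\ge0$, and $\Ric>0$ at some point. If $X$ has a finite mass weight, then $X\cong\C^2$, and the $L^2$ holomorphic sections of $K_X^{-m}$ form a finite-dimensional space for each $m\ge1$.
\end{prop}

It remains to produce the weight.

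\begin{theorem}\label{thm:weight}
A complete noncompact K\"ahler surface with $\Ric\ge0$, $B^\perp\ge0$, and $B^\perp>0$ at some point has a finite mass weight.
\end{theorem}

The key idea is taken from \cite{DPS3}: replace the Monge-Amp\`ere operator by truncated Bellman operators and add a small zeroth order term, so that no pseudoconvex exhaustion is needed. There $BK>0$ gives a gradient estimate, and a Busemann function supplies the subsolution. We replace the first by a Laplacian estimate, and build the second from the heat kernel. That second order estimates need only $B^\perp\ge0$ is familiar in the compact case \cite{WYZ}, and our heat flow arguments follow Ni and Tam \cite{NT} and \cite{NN}. The proof of Proposition \ref{prop:unif} follows the algebraisation scheme of Mok \cite{M}, Demailly \cite{D2} and Chen and Zhu \cite{CZ2}, but uses neither an exhaustion nor a curvature bound.

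\subsection*{Higher dimensions} The question remains open for $n\ge3$. Our last step uses the classification of affine surfaces.

\subsection*{AI usage} This paper was written by an AI system.

\section{A bounded form with finite Monge-Amp\`ere mass}

From now on $X$ is a complete noncompact K\"ahler surface with $\Ric\ge0$ and $B^\perp\ge0$. Fix $o\in X$, and put $r=d(o,\cdot)$, $B_R=\{r<R\}$ and $dd^c=\sqrt{-1}\partial\bar\partial$. Functions are integrated against $\omega^2$.

Write a real $(1,1)$-form as $\theta=\tau(\theta)\omega+\sigma(\theta)$ with $\sigma$ primitive. We normalise the inner product of primitive forms by $\sigma\wedge\sigma'=-\langle\sigma,\sigma'\rangle\omega^2$, so that $\theta$ has eigenvalues $\tau\pm|\sigma|$. Let $\Delta=\frac14\operatorname{tr}\nabla^2$, so that $\Delta u=\tau(dd^cu)$. For closed $\theta$ the Bochner formula reads
\begin{equation}\label{eq:bochner}
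\sigma(dd^c\tau)=\Delta\sigma-\cR\sigma,\qquad \langle\cR\sigma,\sigma\rangle=c\,R_{1\bar12\bar2}|\sigma|^2\ge0,
\end{equation}
where $c>0$ is universal and the unitary frame diagonalises $\sigma$. Suppose that closed forms evolve by
\begin{equation}\label{eq:flow}
\partial_t\theta=dd^c\tau(\theta),
\end{equation}
as $dd^cu$ does when $u$ solves the heat equation $\partial_tu=\Delta u$. Then $\tau$ solves the heat equation, and every smooth, convex, rotation invariant function of $\sigma$ is a subsolution.

\subsection{Truncated Bellman operators}
The least eigenvalue is the Bellman operator
$$\lm(\theta)=\min_{|b|\le1}\big(\tau-\langle b,\sigma\rangle\big).$$
For $0<\ep\le1/2$ we restrict to $|b|\le1-\ep$ and smooth the result:
$$F_\ep(\theta)=\tau-(1-\ep)N_\ep(\sigma),\qquad N_\ep(\sigma)=\sqrt{|\sigma|^2+\ep^2}-\ep.$$
For a primitive form $b$ put $L_bu=\Delta u-\langle b,\sigma(dd^cu)\rangle$.

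\begin{lemma}\label{lem:F}
\begin{enumerate}
\item $F_\ep$ is smooth, concave and uniformly elliptic. Its linearisation is $L_b$ with $b=(1-\ep)\sigma/\sqrt{|\sigma|^2+\ep^2}$.
\item $\lm(\theta)\le F_\ep(\theta)\le\tau-(1-\ep)|\sigma|+\ep$.
\item Along \eqref{eq:flow}, $F_\ep(\theta)$ is a supersolution of the heat equation.
\item If $\theta$ is closed, then $\Delta F_\ep(\theta)\le L_b\tau-\langle b,\cR\sigma\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $N_\ep$ is convex and $|\sigma|-\ep\le N_\ep\le|\sigma|$. This gives (1)--(3). Convexity also gives $\Delta F_\ep(\theta)\le\Delta\tau-\langle b,\Delta\sigma\rangle$, and (4) follows from \eqref{eq:bochner}.
\end{proof}

\subsection{Preliminary constructions}
Let $P_t=e^{t\Delta}$. We use the standard consequences of $\Ric\ge0$ (see \cite{Li,NT}): volume doubling, at least linear volume growth, two-sided Gaussian bounds for the heat kernel, the estimate $|\nabla P_tf|\le Ct^{-1/2}\sup|f|$, the elliptic and parabolic mean value inequalities, and the maximum principle for subsolutions whose space-time $L^2$ norm on $B_R$ grows polynomially. Bounded harmonic functions are constant. Hence, if $f$ is bounded and subharmonic, both $P_tf(o)$ and the average of $f$ over $B_R$ tend to $\sup f$.

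\begin{lemma}\label{lem:prelim}
\begin{enumerate}
\item If $u$ solves the heat equation and $|u|\le M$ on $B(x,R)\times[t-R^2,t]$, then $|dd^cu|(x,t)\le CM/R^2$.
\item There is a smooth exhaustion $\rho\ge0$ with $|\nabla\rho|+|dd^c\rho|\le C$. Hence there are cut-off functions $\chi_R$, equal to $1$ on $\{\rho\le R\}$, with $|\nabla\chi_R|+|dd^c\chi_R|\le C/R$.
\item Let $|b|\le1$ and $\delta>0$. If $w$ is smooth, bounded above, and $L_bw\ge\delta w$ on $\{w>0\}$, then $w\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Integrate the evolution equations of $u^2$ and $|\nabla u|^2$ against Lipschitz cut-offs. This bounds the mean of $|\nabla^2u|^2$ over a smaller cylinder by $CM^2/R^4$. Since $|dd^cu|^2$ is a subsolution, (1) follows from the mean value inequality. For (2) take $\rho=P_1r$, and use (1) and $|P_tr-r|\le C\sqrt t$. For (3), at a maximum point of $w-\alpha\rho$ we have $\delta w\le C\alpha$. Now let $\alpha\to0$.
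\end{proof}

The next lemma takes the place of the Busemann function.

\begin{lemma}\label{lem:background}
Suppose $B^\perp>0$ at some point. There exist a smooth, bounded, exact form $\theta_0>0$ and a smooth closed form $\beta=\omega+\varsigma$, with $\varsigma$ primitive and $|\varsigma|\le1$, such that the averages of $f=\theta_0\wedge\beta/\omega^2$ over $B_R$ tend to $0$ as $R\to\infty$.
\end{lemma}
\begin{proof}
Let $H_t$ be the heat kernel centred at $o$. Both $H_t(o)$ and $\sup H_t$ are comparable to $1/\vol B_{\sqrt t}$, so $t^{1/4}H_t(o)\to0$. Hence there are $t_j\to\infty$ with
$$m_j:=-\Delta H_{2t_j}(o)\ge H_{2t_j}(o)/(8t_j).$$
Put $\eta_j(t)=-m_j^{-1}dd^cH_t=\tau_j(t)\omega+\sigma_j(t)$ for $t\ge t_j$. By Lemma \ref{lem:prelim}(1), $|\eta_j|\le C$, $|\partial_t\eta_j|\le C/t_j$, and each $\eta_j(t)$ tends to zero at spatial infinity. Along a subsequence, $\eta_j(2t_j+s)$ converges locally smoothly to a bounded, exact, stationary solution $\eta$ of \eqref{eq:flow}. The function $\tau(\eta)$ is bounded and harmonic, and equals $1$ at $o$. Thus $\eta=\omega+\sigma$, where $\sigma$ is closed and $|\sigma|^2$ is subharmonic. Let $a=\sup|\sigma|$.

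We claim that $a\le1$. For $0\le s\le t_j$ put
$$I_j(s)=P_s\big(\langle\sigma_j(2t_j-s),\sigma\rangle\big)(o).$$
The form $a\omega+\sigma$ is closed and semipositive, and $P_{t_j}(\tau_j(t_j))(o)=1$. So
$$a-I_j(t_j)=\int H_{t_j}\,\eta_j(t_j)\wedge(a\omega+\sigma)=\frac1{m_j}\int\sqrt{-1}\partial H_{t_j}\wedge\bar\partial H_{t_j}\wedge(a\omega+\sigma)\ge0.$$
For each real $\lambda$, $|\sigma_j+\lambda\sigma|^2$ is a bounded subsolution. Hence $P_s(|\sigma_j(2t_j-s)+\lambda\sigma|^2)(o)$ is nondecreasing in $s$. Its increment from $T$ to $t_j$ is a nonnegative quadratic polynomial in $\lambda$, and the discriminant gives
$$|I_j(t_j)-I_j(T)|^2\le C\big(a^2-P_T(|\sigma|^2)(o)\big).$$
Let $j\to\infty$, so that $I_j(T)\to P_T(|\sigma|^2)(o)$, and then let $T\to\infty$. We obtain $a^2\le a$, which proves the claim.

Suppose $a=1$. If $|\sigma|$ attained the value $1$ it would be constant, and then $\langle\cR\sigma,\sigma\rangle\equiv0$. This is impossible where $B^\perp>0$. So $\eta>0$, and we take $\theta_0=\beta=\eta$. Then $f=1-|\sigma|^2$, whose averages tend to $0$.

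Suppose $a<1$, so that $\eta\ge2c\,\omega$ for some $c>0$. Write $\eta_j$ for $\eta_j(2t_j)$, and fix $q<1$ with $cq/(1-q)>C+1$. Inductively choose radii $R_j\uparrow\infty$, with $R_0=0$, and a subsequence $\eta_0,\eta_1,\dots$ such that
$$\sum_{i<j}|\eta_i|\le q^j\ \text{ outside }B_{R_j},\qquad \eta_j\ge c\,\omega\ \text{ on }B_{R_j}.$$
Put $\theta_0=\sum q^j\eta_j$. On $B_{R_{j+1}}\setminus B_{R_j}$ we have
$$0<q^j\Big(\frac{cq}{1-q}-C-1\Big)\omega\le\theta_0\le C'q^j\omega.$$
So $\theta_0$ is positive and tends to zero at infinity, and we take $\beta=\omega$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weight}}
Put $\tau_0=\tau(\theta_0)$. Choose a smooth function $h\not\equiv0$ with $0\le h\le\lm(\theta_0)$, whose support $Q$ is compact and lies in the set where $B^\perp>0$. For $0<\delta\le1$ consider
\begin{equation}\label{eq:bellman}
F_\ep(\theta)=h+\delta v,\qquad \theta=\theta_0+dd^cv.
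\end{equation}
On each smooth bounded domain there is a smooth solution with zero boundary values \cite{T,CKNS}. The maximum principle gives $0\le\delta v\le\sup\tau_0$. By the interior estimates for concave uniformly elliptic equations, a subsequence along an exhaustion converges to a smooth solution $v$ on $X$ with the same bounds.

Write $\theta=\tau\omega+\sigma$, and let $L=L_b$ be the linearisation at $\theta$. Since $F_\ep(\theta)\ge0$, we have $\tau\ge0$ and $|\sigma|\le2\tau+1$. Below, $C$ is independent of $\ep$ and $\delta$. For $0\le s\le1$ put
$$v_s=P_sv+\int_0^sP_t\tau_0\,dt,\qquad \theta^s=\theta_0+dd^cv_s.$$
Then $\partial_sv_s=\Delta v_s+\tau_0=\tau(\theta^s)$, so $\theta^s$ solves \eqref{eq:flow}.

\begin{lemma}\label{lem:bounded}
We have $F_\ep(\theta^s)\ge P_s(h+\delta v)$ and $\tau\le C/\delta$.
\end{lemma}
\begin{proof}
Since $v$ is bounded and $\Delta v\ge-C$, the integral $\int_{B_R}|\nabla v|^2$ grows polynomially in $R$. So does $\int_0^1\int_{B_R}|\nabla^2v_s|^2$, by the integration used in Lemma \ref{lem:prelim}(1); the term $\langle\nabla v_s,\nabla\tau_0\rangle$ is integrated by parts and absorbed. The maximum principle and Lemma \ref{lem:F}(3) now give the first assertion. Consequently $F_\ep(\theta^s)\ge h+\delta v_s-Cs$. By concavity,
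$$L(v_s-v)\ge F_\ep(\theta^s)-F_\ep(\theta)\ge\delta(v_s-v)-Cs.$$
Lemma \ref{lem:prelim}(3) gives $v_s-v\le Cs/\delta$. Divide by $s$ and let $s\to0$.
\end{proof}

\begin{prop}\label{prop:laplace}
We have $|\theta|\le C$.
\end{prop}
\begin{proof}
Apply $\Delta$ to \eqref{eq:bellman}. By Lemma \ref{lem:F}(4),
$$L\tau\ge\langle b,\cR\sigma\rangle+\Delta h+\delta(\tau-\tau_0).$$
Outside $Q$ the first term is nonnegative and $\Delta h=0$. On $Q$ we have $\cR\ge c>0$, and so
$$\langle b,\cR\sigma\rangle\ge c(1-\ep)N_\ep(\sigma)=c(\tau-h-\delta v)\ge c(\tau-C).$$
Hence there is $C_1$, independent of $\ep$ and $\delta$, with $L\tau\ge\delta(\tau-C_1)$ on $\{\tau>C_1\}$. As $\tau$ is bounded, Lemma \ref{lem:prelim}(3) gives $\tau\le C_1$.
\end{proof}

\begin{lemma}\label{lem:discount}
For each $\ep$ there is $\delta$ such that $\delta v\le C\ep$ on $B_{1/\ep}$.
\end{lemma}
\begin{proof}
Put $\beta_\ep=\omega+(1-\ep)\varsigma$ and $L'u=dd^cu\wedge\beta_\ep/\omega^2=L_{(1-\ep)\varsigma}u$. By Lemma \ref{lem:F}(2),
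$$\delta v\le F_\ep(\theta)\le\theta\wedge\beta_\ep/\omega^2+\ep\le L'v+f+C\ep.$$
Lemma \ref{lem:prelim}(3) therefore gives
$$\delta v\le C\ep+\delta\int_0^\infty e^{-\delta t}e^{tL'}f\,dt.$$
Since $\beta_\ep$ is closed, $L'$ is a symmetric, uniformly elliptic operator in divergence form. By Saloff-Coste \cite{SC}, its heat kernel is at most $C_\ep\vol B(x,\sqrt t)^{-1}e^{-d(x,y)^2/(C_\ep t)}$. The averages of $f\ge0$ tend to zero, so $e^{tL'}f\to0$ locally uniformly as $t\to\infty$. The lemma follows.
\end{proof}

Choose $\delta$ in this way and let $\ep\to0$. By Lemma \ref{lem:F}(2) and Proposition \ref{prop:laplace}, $\theta\ge-C\ep\,\omega$ and $\lm(\theta)\to h$ locally uniformly. In particular $\theta\wedge\theta\to0$ locally uniformly outside $Q$.

The maximum principle gives $\tau(\theta^s)=P_s\tau$. As $F_\ep(\theta^s)\ge0$, the forms $\theta^s$ are uniformly bounded. The functions $v_1-v=\int_0^1P_s\tau\,ds$ are uniformly bounded and uniformly Lipschitz. Along a subsequence, then, $\theta^s|_{s=1}$ converges locally smoothly to a form $\Theta$, and $v-v_1$ converges locally uniformly to a function $\phi$. The form $\Theta$ is bounded and exact, its trace is Lipschitz, and $\lm(\Theta)\ge P_1h>0$. The weak limit of $\theta$ is $\Theta+dd^c\phi$, which is therefore bounded and semipositive. Its square vanishes outside $Q$, because the Monge-Amp\`ere operator is continuous under uniform convergence \cite{BT}. This proves Theorem \ref{thm:weight}. \qed

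\section{Uniformisation}

We keep the hypotheses of Proposition \ref{prop:unif} until the final paragraph. Now $\theta$ denotes $\Theta+dd^c\phi$, and $Q$ is a compact set outside which $\theta^2=0$.

\subsection{Holomorphic sections}
Since $\Theta$ is exact, it is the curvature of a Hermitian holomorphic line bundle $E$ that is topologically trivial. Let $\Ht$ denote $L^2$ holomorphic sections, and put $A_k=\Ht(E^k)$. H\"ormander's estimate on complete K\"ahler manifolds \cite{D1} has two consequences. For fixed $m\ge-1$, the space $\Ht(E^k\otimes K_X^{-m})$ generates $1$-jets along any given finite set once $k$ is large. Also, $\Ht(K_X^{-m})$ generates $1$-jets at a given point where $\Ric>0$ once $m$ is large.

\begin{lemma}\label{lem:BW}
If $s$ lies in $A_k$ or in $\Ht(E^k\otimes K_X)$, where $k\ge1$, then $\sup_X|s|^2e^{-k\phi}=\max_Q|s|^2e^{-k\phi}$. Both spaces have dimension at most $Ck^2$.
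\end{lemma}
\begin{proof}
We compare masses as in \cite{CZ2,DPS2}. Choose $t_0,t_1,t_2\in A_l$ that generate $1$-jets at some point. For $0<\alpha<1$ put
$$u=\frac{1-\alpha}{k}\log|s|^2+\frac\alpha l\log\sum|t_i|^2-\phi.$$
Since $\Ric\ge0$, we have $\theta+dd^cu\ge0$. Off a proper analytic subset this form is smooth and positive. Take $T>\max_Qu$, and let $w=\max(u-T,0)$ and $\theta_w=\theta+dd^cw\ge0$. Then $w$ is locally Lipschitz, and $w+w^2\le C(|s|^2+\sum|t_i|^2)$ is integrable. With $\chi=\chi_R$, integration by parts gives
$$\int\chi^2w\,\theta_w\wedge\omega\le C\int\big(w+|\nabla\chi|^2w^2\big)\le C.$$
Consequently
$$\int\chi^4(\theta_w^2-\theta^2)=\int w\,dd^c\chi^4\wedge(\theta_w+\theta)\le\frac CR\int\chi^2w\,(\theta_w+\theta)\wedge\omega\le\frac{C}{R}.$$
Near $Q$ we have $\theta_w=\theta$, and elsewhere $\theta^2=0$. So $\theta_w^2=0$ outside $Q$, and the open set $\{u>T\}$ must be empty. Letting $\alpha\to0$ proves the first assertion.

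Cover $Q$ by finitely many coordinate balls whose doubles also lie in charts. If $s$ vanishes to order $N$ at their centres, the Schwarz lemma gives $\max_Q|s|\le C^k2^{-N}\max_Q|s|$. So $s=0$ once $N\ge C'k$, and the dimension bound follows.
\end{proof}

In particular these sections are bounded, and $A_kA_l\subset A_{k+l}$. The ratios of sections of equal degree form a field $\cK$.

This field is finitely generated of transcendence degree two, by Siegel's argument. Fix algebraically independent $g_1,g_2$, ratios with a common denominator in $A_k$. Suppose a ratio $g$ from $A_l$ has degree at least $d$ over $\C(g_1,g_2)$. The monomials $g_1^ig_2^jg^e$ with $i+j\le N$ and $e<d$ give $dN^2/2\le\dim A_{kN+ld}$. Letting $N\to\infty$ yields $d\le2Ck^2$.

\begin{lemma}\label{lem:grad}
If $s\in A_k$, then $|\nabla s|$ is bounded.
\end{lemma}
\begin{proof}
The section $\Delta s$ is a constant multiple of $\tau(\Theta)s$. So the $L^2$ mean of $|\nabla s|$ over every unit ball is bounded. Commuting derivatives gives
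$$\Delta\nabla s=\tfrac14\Ric(\nabla s)+O(|\nabla s|+|s|),$$
because the only derivatives of $\Theta$ that occur are $d\tau(\Theta)$ and the divergence of $\Theta$, which is determined by $d\tau(\Theta)$. Hence $w=|\nabla s|^2+|s|^2$ satisfies $\Delta w\ge-Cw$, and the mean value inequality applies.
\end{proof}

\subsection{Algebraic charts}
Fix $x\in X$. For suitable large $k$, choose $s_0,\dots,s_N\in A_k$ and $t\in\Ht(E^k\otimes K_X^{-2})$ such that $s_0(x)\ne0$, $t(x)\neq0$, the functions $g_i=s_i/s_0$ generate $\cK$, and $G=(g_1,g_2)$ is a coordinate system at $x$. Put
$$W=s_0^3\,dg_1\wedge dg_2,\qquad U=\{s_0W\ne0\}.$$
By Lemma \ref{lem:grad}, $W$ is a bounded element of $\Ht(E^{3k}\otimes K_X)$. For $l\ge0$ and $m\ge1$, multiplication by $W^m$ therefore gives an injection
\begin{equation}\label{eq:inject}
\Ht(E^l\otimes K_X^{-m})\hookrightarrow A_{l+3km}.
\end{equation}
In particular $a=tW^2/s_0^7$ lies in $\cK$. Let $\Omega_1,\dots,\Omega_d$ be an orthonormal basis of $\Ht(E^{4k}\otimes K_X)$. The functions $b_i=\Omega_i/(s_0W)$ also lie in $\cK$, as one sees on multiplying numerator and denominator by a nonzero element of some $\Ht(E^l\otimes K_X^{-1})$.

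Let $V$ be the normalisation of the Zariski closure of the image of $(g_1,\dots,g_N)$. It is an affine surface with function field $\cK$, and we have a holomorphic map $\Gamma:\{s_0\ne0\}\to V$. On $U$ this map is locally injective, hence locally biholomorphic because $V$ is normal. It is injective on $U$ because $\cK$ separates points. In particular the fibres of $G|_U$ are finite.

\begin{lemma}\label{lem:OT}
On $U$ we have $1\le C(1+|G|^2)^3|s_0|^2\sum|b_i|^2$.
\end{lemma}
\begin{proof}
This is the Ohsawa-Takegoshi argument, which we repeat because $U$ is not known to be Stein. We use the following theorem \cite{D3}. Let $Y$ admit a complete K\"ahler metric, and let a Hermitian line bundle on $Y$ have curvature $\Xi$. Suppose $\eta,\lambda>0$ are smooth and bounded, and
$$\Pi=\eta\,\Xi-dd^c\eta-\lambda^{-1}\sqrt{-1}\partial\eta\wedge\bar\partial\eta>0.$$
Then for every $\bar\partial$-closed, compactly supported $(2,1)$-form $g$ with values in the bundle there is $f$ with $\bar\partial f=g$ and $\int(\eta+\lambda)^{-1}|f|^2\le2\int|g|^2_\Pi$. Here $|g|^2_\Pi$ is the volume density obtained by measuring the $(0,1)$-part with $\Pi$.

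Fix $y\in U$, and put $z=G-G(y)$ and $Y=U\setminus\{z=0\}$. The section $s_0W$ is bounded, and its bundle has curvature at most $C\omega$. So $C'\omega-dd^c\log(C'-\log|s_0W|^2)$ is a complete K\"ahler metric on $U$ for large $C'$. Removing finitely many points preserves the existence of such a metric.

Multiply the metric of $E^k$ by $|z|^{-4}(1+|z|^2)^{-1}$. For small $\ep$ put
$$q=\frac{|z|^2}{1+|z|^2},\qquad \xi=3-\log(q+\ep^2),\qquad \eta=\xi+\log\xi,\qquad \lambda=(1+\xi)^2.$$
Then $\Pi=\eta\,\Xi-(1+1/\xi)dd^c\xi$. Since $\xi\ge2$ and $\Xi\ge dd^c\log(1+|z|^2)$,
$$\Pi\ge dd^c\log\big((1+\ep^2)|z|^2+\ep^2\big),$$
which is at least $c\,\ep^{-2}dd^c|z|^2$ where $|z|\le\ep$. Let $e$ be a local frame of $E^k$ with $|e(y)|=1$. Let $\chi$ be a cut-off at scale $\ep$ around $y$ in the coordinates $z$, and take $g=\bar\partial(\chi e\,dz_1\wedge dz_2)$. For small $\ep$, $\int|g|_\Pi^2$ is bounded by a universal constant.

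The solution $f$ vanishes at $y$, since $|z|^{-4}$ is not integrable there. As $(\eta+\lambda)q^2\le C$, in the original metric we have $\int|f|^2(1+|z|^2)^{-3}\le C$. Moreover $|s_0|^2(1+|z|^2)\le C(1+|G(y)|^2)$. So $\Omega=s_0^3(\chi e\,dz_1\wedge dz_2-f)$ is holomorphic and square integrable, and hence extends to $X$. It satisfies
$$\Omega(y)=W(y)\,e(y),\qquad \|\Omega\|^2\le C(1+|G(y)|^2)^3.$$
Expanding $\Omega$ in the basis $\Omega_i$ proves the lemma.
\end{proof}

A rational function that is holomorphic near a smooth point is regular there. So $\Gamma(x)$ has a smooth affine neighbourhood $V^0\subset V$ on which $G$ is \'etale, $a$ and the $b_i$ are regular, and $a\ne0$.

\begin{lemma}\label{lem:onto}
We have $V^0\subset\Gamma(U)$.
\end{lemma}
\begin{proof}
Otherwise there is a point $p\in V^0$ on the boundary of $\Gamma(U)$. Take a ball $B\Subset V^0$ centred at $p$ in the coordinates $G$, with Euclidean metric $\omega_e$. Identify $B'=B\cap\Gamma(U)$ with a subset of $X$, and write $\omega^2=J\omega_e^2$ there.

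By Lemma \ref{lem:OT}, $|s_0|\ge c>0$ on $B'$. By Lemma \ref{lem:grad}, $dg_1$ and $dg_2$ are then bounded with respect to $\omega$. Thus $\omega\ge c\,\omega_e$, and so $\omega\le CJ\omega_e$. Next, $t=a\,s_0\,(dg_1\wedge dg_2)^{-2}$ is square integrable, which gives $\int_{B'}J^3\omega_e^2<\infty$. By H\"older's inequality,
$$\int_{B'}\sqrt J\,|G-G(p)|^{-3}\,\omega_e^2<\infty.$$
Hence almost every radius of $B$ meets $B'$ in a set of finite $\omega$-length.

Choose such a radius that meets $B'$. Follow it towards $p$ from a point of $B'$ until it first leaves $B'$, at $p'$. By completeness this path converges to a point $y\in X$. We have $s_0(y)\ne0$ and $\Gamma(y)=p'$. Since $a(p')\ne0$, also $W(y)\ne0$. So $p'\in\Gamma(U)$, a contradiction.
\end{proof}

Thus $x$ has a dense open neighbourhood $U_x=U\cap\Gamma^{-1}(V^0)$ that is a smooth affine surface with function field $\cK$. The birational map between two such charts is regular on their intersection. Conversely, wherever it is regular it agrees with the identity of $X$, by analytic continuation. So the intersections are Zariski open and the transition maps are algebraic. Since $X$ is Hausdorff, every finite union of charts is a smooth separated algebraic surface, and hence is quasi-projective.

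\subsection{Proofs of Proposition \ref{prop:unif} and Theorem \ref{thm:main}}

\begin{lemma}\label{lem:isotropic}
Suppose an open subset of $X$ is the complement of a curve $D$ in a smooth projective surface $Z$. Then the intersection form vanishes on the subspace $D^\perp\subset H^2(Z,\mathbb R)$ orthogonal to the components of $D$.
\end{lemma}
\begin{proof}
The Weitzenb\"ock term on $2$-forms is nonnegative. It is $\cR$ on primitive $(1,1)$-forms, zero on $\omega$, and a positive multiple of the scalar curvature on $(2,0)$-forms. So $L^2$ harmonic $2$-forms on $X$ are parallel, and they vanish because the volume is infinite.

Classes in $D^\perp$ are represented by closed forms $\gamma,\gamma'$ with compact support in $Z\setminus D\subset X$. By the Hodge decomposition on $X$, $\gamma$ is an $L^2$ limit of differentials of compactly supported forms. Hence $\int\gamma\wedge\gamma'=0$.
\end{proof}

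\begin{lemma}
$X$ is an affine surface with $\Pic X=0$, and its units are constant.
\end{lemma}
\begin{proof}
Exhaust $X$ by finite unions of charts $X_1\subset X_2\subset\cdots$, with $X_1$ affine. Write $X_j=Z_j\setminus D_j$ with $Z_j$ smooth projective and $D_j$ a curve. Let $n_j$ be the number of irreducible curves in $X_j\setminus X_1$.

The difference $c_0$ between $b_2(Z_j)$ and the number of components of $Z_j\setminus X_1$ is unchanged by blowing up boundary points, so it is independent of $j$. So is the birational invariant $b^+(Z_j)$. By Lemma \ref{lem:isotropic},
$$c_0+n_j\le\dim D_j^\perp\le b^+(Z_j).$$
So $n_j$ is constant for $j\ge j_0$, and $X_j\setminus X_{j_0}$ is then finite. Each of its points is an end of $X_{j_0}$, which has finitely many ends. Hence the sequence stabilises, and $X=Z\setminus D$ with $Z$ smooth projective and $D$ a simple normal crossing divisor.

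Since $\Ric>0$ somewhere, the splitting theorem shows that $X$ has one end, so $D$ is connected. Since $X$ is simply connected, so is $Z$, and $\Pic Z\subset H^2(Z,\ZZ)$. The kernel of $H^2(Z,\ZZ)\to H^2(X,\ZZ)$ is spanned by the components $D_i$ of $D$. Therefore $\Pic X$ embeds in $H^2(X,\ZZ)$, which is torsion free. A unit has winding number zero around each $D_i$, so it extends to $Z$ and is constant.

The divisor of a nonzero $s\in A_l$ is algebraic, because $s^k/s_0^l$ is regular on each chart. Its class $c_1(E^l)$ vanishes, so it is the divisor of a regular function. Hence $\cK$ is the fraction field of the ring of regular functions. Take two algebraically independent regular functions $f_1,f_2$. The moving part of the linear system spanned by $1,f_1,f_2$ has positive square, and it has a member supported on $D$. So the intersection matrix of $D$ has a positive eigenvalue.

As $D$ is connected, the Perron-Frobenius theorem gives a divisor $P=\sum p_iD_i$ with all $p_i>0$ and all $P\cdot D_i>0$. There are no compact curves in $X$, since $\Theta$ is positive and exact. By Nakai's criterion $P$ is ample, and $X$ is affine.

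Finally, a divisor class in $D^\perp$ has square zero and is orthogonal to $P$. It is numerically trivial by the Hodge index theorem. So the $D_i$ span $\Pic Z\otimes\mathbb Q$, and $\Pic X$ is torsion. Hence $\Pic X=0$.
\end{proof}

\begin{lemma}
$H^0(Z,m(K_Z+D))=0$ for every $m\ge1$.
\end{lemma}
\begin{proof}
We first record a growth estimate. Let $f=s/s'$ be a holomorphic function, where $s,s'$ are sections whose norms grow polynomially in $r$, and $\Delta\log|s'|\ge-\lambda$. Then for large $R$,
\begin{equation}\label{eq:growth}
\sup_{B_R}\log|f|\le C(\log R+\lambda R^2).
\end{equation}
Indeed, $\log^+|f|\le C\log(2+r)-\log|s'|$, and $P_t\log|s'|\ge\log|s'|-\lambda t$. Evaluate $P_{R^2}\log^+|f|$ at a fixed point where $s'\ne0$. The Gaussian lower bound and the mean value inequality then give \eqref{eq:growth}. In particular, every regular function satisfies $\log|f|\le C(1+r^2)$, since it is a ratio of sections in some $A_k$.

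Suppose $0\ne\Omega\in H^0(Z,m(K_Z+D))$, and let $\mu=|\Omega|_\omega^{2/m}$. As $\Ric\ge0$, $\log\mu$ is psh, so $\mu$ is subharmonic. Fix a closed algebraic embedding $\iota:X\to\C^N$. Since $\Omega$ has logarithmic poles,
\begin{equation}\label{eq:logvol}
\int_{B_R}\mu\le C\Big(1+\sup_{B_R}\log^+|\iota|\Big)^2.
\end{equation}
The right side is $O(R^4)$. So $\mu$ grows polynomially, by the mean value inequality.

For large $l$, choose $t_0,t_1,t_2\in\Ht(K_X^{-ml})$ generating $1$-jets at a point. The holomorphic functions $f_i=t_i\Omega^l$ lie in $\cK$ by \eqref{eq:inject}, and they grow polynomially by the mean value inequality. The ratios $f_1/f_0$ and $f_2/f_0$ are algebraically independent. So every regular function $f$ satisfies an equation
$$a_0f^d+\dots+a_d=0,\qquad a_i\in\C[f_0,f_1,f_2],\quad a_0\ne0.$$
Then $a_0f$ grows polynomially, and so does $f$, by \eqref{eq:growth} with $\lambda=0$.

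Now \eqref{eq:logvol} gives $\int_{B_R}\mu\le C(\log R)^2$. Volumes grow at least linearly, so the mean value inequality forces $\mu\equiv0$. This is a contradiction.
\end{proof}

By the theorem of Fujita, Miyanishi and Sugie \cite{F,MS}, a smooth complex affine surface with trivial Picard group, constant units and logarithmic Kodaira dimension $-\infty$ is isomorphic to $\C^2$. The last two lemmas verify these hypotheses. The spaces $\Ht(K_X^{-m})$ are finite-dimensional by \eqref{eq:inject} and Lemma \ref{lem:BW}. This proves Proposition \ref{prop:unif}. \qed

\medskip
Finally, let $X$ be as in Theorem \ref{thm:main}. Theorem \ref{thm:weight} and Proposition \ref{prop:unif} apply to its universal cover $\widetilde X$, so $\widetilde X\cong\C^2$. For large $m$ the space $\Ht(K_{\widetilde X}^{-m})$ is nonzero and finite-dimensional. If $t_1,\dots,t_d$ is an orthonormal basis, then $\sum|t_i|^2$ is nonzero, integrable and invariant under deck transformations. Hence $\pi_1(X)$ is finite. No nontrivial finite group acts freely on a contractible manifold, so $X=\widetilde X$. This proves Theorem \ref{thm:main}. \qed

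\begin{thebibliography}{99}
\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. 37 (1976).
\bibitem{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{CZ1} B.-L. Chen and X.-P. Zhu, \emph{Volume growth and curvature decay of positively curved K\"ahler manifolds}, Q. J. Pure Appl. Math. 1 (2005).
\bibitem{CZ2} B.-L. Chen and X.-P. Zhu, \emph{Positively curved complete noncompact K\"ahler manifolds}, Acta Math. Sci. 29B (2009).
\bibitem{Ch} X. X. Chen, \emph{On K\"ahler manifolds with positive orthogonal bisectional curvature}, Adv. Math. 215 (2007).
\bibitem{DPS1} V. Datar, V. P. Pingali and H. Seshadri, \emph{Uniformisation of complete K\"ahler surfaces with positive sectional curvature}, arXiv:2604.11220.
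\bibitem{DPS2} V. Datar, V. P. Pingali and H. Seshadri, \emph{The top Yau--Yang conjecture for K\"ahler manifolds with positive sectional curvature}, arXiv:2606.19806.
\bibitem{DPS3} V. Datar, V. P. Pingali and H. Seshadri, \emph{Positive bisectional curvature, Ricci mass, and the fundamental group}, arXiv:2610.09989.
\bibitem{D1} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem{D2} J.-P. Demailly, \emph{Mesures de Monge-Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France 19 (1985).
\bibitem{D3} J.-P. Demailly, \emph{On the Ohsawa-Takegoshi-Manivel $L^2$ extension theorem}, Progr. Math. 188, Birkh\"auser, 2000.
\bibitem{F} T. Fujita, \emph{On Zariski problem}, Proc. Japan Acad. Ser. A 55 (1979).
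\bibitem{GZ} H. Gu and Z. Zhang, \emph{An extension of Mok's theorem on the generalized Frankel conjecture}, Sci. China Math. 53 (2010).
\bibitem{Li} P. Li, \emph{Geometric Analysis}, Cambridge University Press, 2012.
\bibitem{MS} M. Miyanishi and T. Sugie, \emph{Affine surfaces containing cylinderlike open sets}, J. Math. Kyoto Univ. 20 (1980).
\bibitem{M} N. Mok, \emph{An embedding theorem of complete K\"ahler manifolds of positive bisectional curvature onto affine algebraic varieties}, Bull. Soc. Math. France 112 (1984).
\bibitem{NN} L. Ni and Y. Niu, \emph{Gap theorem on K\"ahler manifolds with nonnegative orthogonal bisectional curvature}, J. Reine Angew. Math. 763 (2020).
\bibitem{NT} L. Ni and L.-F. Tam, \emph{Plurisubharmonic functions and the structure of complete K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. 64 (2003).
\bibitem{OAI} OpenAI, \emph{Uniformization of complete K\"ahler manifolds with positive bisectional curvature}, preprint, September 2026.
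\bibitem{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992).
\bibitem{T} N. S. Trudinger, \emph{Fully nonlinear, uniformly elliptic equations under natural structure conditions}, Trans. Amer. Math. Soc. 278 (1983).
\bibitem{Wi} B. Wilking, \emph{A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities}, J. Reine Angew. Math. 679 (2013).
\bibitem{WYZ} D. Wu, S.-T. Yau and F. Zheng, \emph{A degenerate Monge-Amp\`ere equation and the boundary classes of K\"ahler cones}, Math. Res. Lett. 16 (2009).
\bibitem{Wu} J. Wu, \emph{Conditional uniformization of K\"ahler surfaces}, arXiv:2609.18506.
\bibitem{Y} S.-T. Yau, \emph{Open problems in geometry}, in Lectures on Differential Geometry, International Press, 1994.
\end{thebibliography}
\end{document}
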